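\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}
\makeatletter \@addtoreset{equation}{section} \makeatother
\renewcommand{\theequation}{\thesection.\arabic{equation}}
\renewcommand\labelenumi{\rm(\roman{enumi})}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OOO}{{\mathcal O}}
\newcommand{\FFF}{{\mathcal F}}
\newcommand{\GGG}{{\mathcal G}}
\newcommand{\JJJ}{{\mathcal J}}
\newcommand{\KKK}{{\mathcal K}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Spec}{\operatorname{Spec}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
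\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{pusto}[equation]{}

\title{On the degree of Fano fivefolds with canonical Gorenstein singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a Fano fivefold with canonical Gorenstein singularities, of any Picard number, has degree at most $2\cdot1806^2=6523272$. The bound is attained only by $\PP(1806,1204,516,84,1,1)$.
\end{abstract}
\maketitle

\section{Introduction}
How large can the degree of a Fano variety with canonical Gorenstein singularities be? In dimension three the answer was predicted by Fano and Iskovskikh and established by Prokhorov.

\begin{theorem}[\cite{Pr}]\label{th-72}
A Fano threefold $V$ with canonical Gorenstein singularities satisfies $(-K_V)^3\le72$, with equality only for $\PP(3,1,1,1)$ and $\PP(6,4,1,1)$.
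\end{theorem}

The inequality was later extended to all canonical weak Fano threefolds \cite{JLL}, \cite{JZZ}. In higher dimensions the expected answer comes from toric geometry. Put $u_1=1$ and $u_{k+1}=u_k(u_k+1)$, so that the sequence begins $1,2,6,42,1806$.

\begin{conjecture}[cf. {\cite{BKN}}]\label{conj}
A Fano variety $V$ of dimension $n\ge3$ with canonical Gorenstein singularities satisfies $(-K_V)^n\le 2u_n^2$.
\end{conjecture}

Balletti, Kasprzyk and Nill proved this for toric varieties \cite{BKN}. In general the degree is bounded in each dimension by Birkar's theorem \cite{Bir}. See \cite{Bir4} for a very large explicit bound for fourfolds, and \cite{BDY} for the dependence on the singularities. The closest earlier result is due to Bie and Yu.

\begin{theorem}[\cite{BY}]
Let $V$ be a $\QQ$-factorial Fano fourfold of Picard number one with canonical Gorenstein singularities. Then $(-K_V)^4\le3528$, with equality only for $\PP(42,28,12,1,1)$.
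\end{theorem}

\begin{example}\label{ex-main}
The weights of $\PP(1806,1204,516,84,1,1)$ divide their sum $3612$. Hence this fivefold has canonical Gorenstein singularities. Its degree is $2\cdot1806^2$.
\end{example}

Our main result is the five-dimensional analogue of Theorem~\ref{th-72}. Neither $\QQ$-factoriality nor any condition on the Picard number is assumed.

\begin{theorem}\label{th-main}
Let $V$ be a Fano fivefold with canonical Gorenstein singularities. Then
\[
(-K_V)^5\le 2\cdot1806^2=6523272 .
\]
Equality holds if and only if $V\simeq\PP(1806,1204,516,84,1,1)$.
\end{theorem}

This settles Conjecture~\ref{conj} for $n=5$. We do not prove it for $n\ge6$: Lemmas~\ref{lem-member} and~\ref{lem-nonvan} rely on non-vanishing statements for curves and surfaces.

In fact we prove slightly more. Call a Cartier divisor \emph{admissible} if it is linearly equivalent to the pull-back of an ample Cartier divisor under a morphism to a projective variety (possibly a point).

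\begin{theorem}\label{th-gen}
Let $V$ be a weak Fano fivefold with canonical singularities. Assume that some resolution $Y\to V$ carries an admissible divisor $M$ such that $K_Y+M$ is linearly equivalent to an effective exceptional divisor. Then $(-K_V)^5\le2\cdot1806^2$. In case of equality, the anti-canonical model of $V$ is the variety of Example~\ref{ex-main}.
\end{theorem}

Theorem~\ref{th-main} is the case where $M$ is the pull-back of $-K_V$. Here is a non-Gorenstein consequence.

\begin{corollary}
Let $V$ be a Fano fivefold with canonical singularities. Assume that $\dim|-K_V|\ge1$, and that a general $D\in|-K_V|$ is irreducible and normal, with canonical singularities and $K_D\sim0$. Then $(-K_V)^5\le2\cdot1806^2$.
\end{corollary}

Indeed, the different on $D$ is effective and numerically trivial, hence zero. So $(V,D)$ is plt by inversion of adjunction, and it is canonical because $K_V+D\sim0$. One takes for $M$ the proper transform of $D$ on a resolution of the linear system.

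\begin{pusto}
Let us outline the proof. As in \cite{LZ} and \cite{BY}, jets bound the degree in terms of the Harder--Narasimhan slopes of the tangent sheaf. A small slope comes from an algebraic foliation. The Minimal Model Program turns its general leaf into a log Fano pair which is very close to being of general type. In dimension at most two, such pairs are controlled by a theorem of Koll\'ar. This suffices unless $V$ contracts to a variety of Picard number one with a pencil of very small degree.

In the remaining case we obtain a threefold pair with $K_Z+\Delta+S\equiv aS$ and $0<a<1/1806$. Such pairs are studied in \S\ref{sec-three}, which is the core of the paper. A volume inequality for affine surfaces shows that $Z$ has no divisor of small degree. On the other hand, the slopes of the Cox cone of $Z$ and Nadel vanishing on a cyclic cover both produce divisors. Comparing the two gives estimates strong enough to exclude this case.
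\end{pusto}

\section{Notation, conventions and preliminary results}
We work over $\CC$. A \emph{birational contraction} is a birational map whose inverse contracts no divisor. We use the Minimal Model Program (MMP) in the form of \cite{BCHM}, and its version for generalized pairs with non-pseudo-effective adjoint divisor \cite[Lemma 4.4]{BZ}. For vanishing theorems and multiplier ideals see \cite{Laz}.

\begin{pusto}\label{standard}
A boundary $\Delta=\sum(1-1/m_P)P$ is \emph{standard} if all $m_P$ lie in $\ZZ_{>0}\cup\{\infty\}$. A $\QQ$-divisor is \emph{$\Delta$-integral} if its coefficient at $P$ lies in $\frac1{m_P}\ZZ$ whenever $m_P<\infty$. If $\lfloor\Delta\rfloor=0$, then $\Cl(Z,\Delta)$ denotes the group of $\Delta$-integral divisors on $Z$ modulo principal divisors.

Let $(Z,\Delta)$ be lc with $\Delta$ standard, and let $S$ be the normalization of a component of $\lfloor\Delta\rfloor$. Then the different $\Delta_S$ is standard, and $\QQ$-Cartier $\Delta$-integral divisors not containing this component restrict to $\Delta_S$-integral divisors. Both facts follow from the classification of plt surface germs \cite[\S\S3.3, 4.1]{K13}.
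\end{pusto}

\begin{theorem}[\cite{K94}]\label{th-Kollar}
Let $(Z,\Delta+S)$ be a projective lc surface, with $\Delta$ standard and $S\ne0$ reduced.
\begin{enumerate}
\item If $K_Z+\Delta+(1-a)S\equiv0$ with $0<a<1$, then $a\ge1/42$.
\item If $K_Z+\Delta+S$ is ample, then $(K_Z+\Delta+S)^2\ge1/42^2$.
\end{enumerate}
\end{theorem}

We shall repeatedly meet the non-decreasing function
\[
\theta(b)=\max\Bigl(\frac1{42},\ \frac16-\frac6b\Bigr),\qquad b>0 .
\]

\begin{lemma}\label{lem-curve}
Let $\Delta$ be a standard boundary on a smooth projective curve, and assume that $\kappa=\deg(K+\Delta)$ satisfies $0<\kappa<1/6$. Then the curve is $\PP^1$, the boundary consists of three points of finite orders $m_1,m_2,m_3$, and $\kappa\ge\theta(m_1m_2m_3)$.
\end{lemma}
\begin{proof}
The description and the bound $\kappa\ge1/42$ are classical. Let $m_1\le m_2\le m_3$. If $m_1=2$, then $m_2\ge3$ and
\[
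m_1m_2m_3(\kappa-\tfrac16)+6=\tfrac23(m_2-3)(m_3-3)\ge0 .
\]
Otherwise the orders are $(3,3,4)$ or $(3,3,5)$, and one checks the inequality directly.
\end{proof}

\begin{lemma}\label{lem-major}
Let $\gamma_1\ge\dots\ge\gamma_t>0$ and $\beta_1,\dots,\beta_t>0$ have the same sum. Assume that $\sum_{i\le j}\gamma_i\le\sum_{i\le j}\beta_i$ whenever $\gamma_j>\gamma_{j+1}$. Then $\prod\gamma_i\ge\prod\beta_i$, with equality only if $\gamma=\beta$.
\end{lemma}
\begin{proof}
We have $\sum\log(\beta_i/\gamma_i)\le\sum(\beta_i-\gamma_i)/\gamma_i\le0$, the second inequality by Abel summation.
\end{proof}

Finally, if $H$ is nef and big and $G\neq0$ is effective, then by \cite[Theorem A]{FKL}
\begin{equation}\label{eq-drop}
\vol(H-G)<\vol(H).
\end{equation}

\section{Some facts on polarized pairs}\label{sec-pol}
\begin{definition}
A \emph{polarized pair} consists of
\begin{itemize}
\item a projective lc pair $(Z,\Delta)$ with $\dim Z\ge1$ and $\Delta$ standard;
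\item an effective $\Delta$-integral divisor $S$;
\item an admissible divisor $N$ on a resolution $\pi\colon Y\to Z$.
\end{itemize}
We require $L:=S+\pi_*N$ to be $\QQ$-Cartier and ample, and
\[
K_Z+\Delta+L\equiv aL,\qquad 0<a<1 .
\]
The number $a$ is the \emph{defect}. The pair is \emph{ordinary} if $N=0$. Write
\[
K_Y+B=\pi^*(K_Z+\Delta),\qquad \pi^*L=N+\Phi .
\]
Then $\Phi\ge0$ by the negativity lemma. We say that the pair has \emph{level} $c$ if $0<c\le1-a$ and $(Y,B+c\Phi)$ is sub-lc.
\end{definition}

\begin{pusto}\label{oper}
The following two operations preserve the defect and the level.

(i) If $\dim Z\ge2$, restrict all the data to the normalization of a component of $\lfloor\Delta\rfloor$, using~\ref{standard}.

(ii) Take a $\QQ$-factorial dlt modification of $(Z,\Delta)$, then a birational contraction onto a $\QQ$-factorial Mori fibre space, and restrict to a general fibre.

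To justify (ii), note that $\Phi$ does not contain the extracted divisors. The generalized pair with boundary $\Delta+cS$ and nef part $cN+(1-a-c)\pi^*L$ is lc and numerically trivial. So it stays lc under birational contractions, and dropping the second summand of the nef part keeps it lc. The transform of $L$ is big, hence ample on the fibre.
\end{pusto}

Put $\ell_0=\frac12$, $\ell_1=\frac56$, $\ell_2=\frac{41}{42}$. Thus $\ell_n=1-1/u_{n+2}$.

\begin{proposition}\label{prop-level}
Let $c$ be a level of an $n$-dimensional polarized pair.
\begin{enumerate}
\item If $n\le2$, then $c\le\ell_n$.
\item If $n\le3$ and $(Z,\Delta)$ is not klt, then $c\le\ell_{n-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof, except for \textup{(i)} with $n=2$]
Let $n=1$ and $c>1/2$. Replacing $N$ by general points, we may assume that the pair is ordinary. Each point $P$ of $S$ then has coefficient $1/m_P$. So $\Delta+S$ is standard, with $k\ge\deg S$ points of coefficient one. In the non-klt case $k\ge\deg S+1$. The positive number $\deg(K_Z+\Delta+S)=a\deg S$ is at least $\frac16$, $\frac12$, $k-2$ for $k=1$, $k=2$, $k\ge3$ respectively. Hence $a\ge\frac16$, and $a\ge\frac12$ in the non-klt case.

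For $n\ge2$, assertion (ii) follows from (i) in smaller dimensions. Indeed, on a dlt modification the divisor $-\varepsilon\lfloor\Delta\rfloor$ is numerically the log canonical divisor of a klt pair. Its MMP ends with a Mori fibre space on which $\lfloor\Delta\rfloor\neq0$. If the base is not a point, pass to a fibre. Otherwise apply~\ref{oper}(i).
\end{proof}

The next three statements, in dimension $n$, use Proposition~\ref{prop-level}(i) only in dimensions less than $n$. The first adapts an argument of Kawamata and Ambro \cite{Kaw}, \cite{Amb}.

\begin{lemma}\label{lem-member}
Consider a polarized pair of level $c$ and dimension $2$ or $3$, with $(Z,\Delta)$ klt. If $\dim Z=3$, assume that $N$ is not big. Then for every $c'<c$ there is an effective $S'\sim L$ such that $(Z,\Delta+c'S')$ is klt.
\end{lemma}
\begin{proof}
We replace $Y$ by higher log resolutions when needed. First we show that some effective $S'\sim L$ exists. Write $N=g^*N_T$, where $g\colon Y\to T$ is a contraction, $T$ is smooth of dimension at most $2$, and $N_T$ is a nef and big Cartier divisor. Since $Z$ is of Fano type, $T$ is rational. By Riemann--Roch, $N_T$ has a section, except possibly when $\dim T=2$ and $K_T\cdot N_T>0$.

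In that case put $D=\lceil-B\rceil$ and $\GGG=g_*\OOO(D)$, and let $r\ge1$ be the rank of $\GGG$. The divisor $D$ is effective and exceptional, and $D-K_Y-\{B\}$ is nef and big. Hence $h^0(kN+D)=\chi(\GGG(kN_T))$ for $k\ge0$. The sheaf $\GGG\otimes\omega_T^{-1}$ is weakly positive \cite[Ch.~2]{Vie}, so $c_1(\GGG)\cdot N_T\ge rK_T\cdot N_T$. Therefore
\[
h^0(N+D)-h^0(D)=\tfrac r2N_T^2+N_T\cdot\bigl(c_1(\GGG)-\tfrac r2K_T\bigr)>0 .
\]
Pushing a member of $|N+D|$ forward and adding $S$, we get $S'$.

Now take $S'$ general, and write $\pi^*S'$ as the sum of a fixed part $\Psi$ and a general member of a free linear system. Suppose that $(Z,\Delta+c'S')$ is not klt. Then $B+c'\Psi$ has a coefficient $\ge1$, whereas all coefficients of $B+c'\Phi$ are $<1$. Choose $\Xi\ge0$ with general coefficients such that $\pi^*L-\Xi$ is ample. For small $\varepsilon>0$ and $0\le s\le1$ put
\[
\Gamma_s=B+c'(1-s)\Phi+c's\Psi+\varepsilon\Xi .
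\]
Then $-(K_Y+\Gamma_s)$ is ample. Take the first $s$ for which a coefficient reaches $1$. This happens for a single divisor $G$, and $\ord_G\Psi>\ord_G\Phi$.

The divisor $D'=\lceil G-\Gamma_s\rceil$ is effective, exceptional, and does not contain $G$. By Kawamata--Viehweg vanishing, the map $H^0(Y,N+D')\to H^0(G,N+D')$ is surjective, and $D'|_G$ and $(N+D')|_G$ have no higher cohomology. Moreover
\[
\chi(G,N+D')\ge\chi(G,D')\ge1 .
\]
The first inequality is clear if $G$ is a curve. If $G$ is a surface, the difference is $\frac12N\cdot(N+D'+(D'-K_G))$, and $D'-K_G$ is big on $G$. So some member of $|N+D'|$ does not contain $G$. It yields an effective divisor linearly equivalent to $L$ whose order along $G$ is $\ord_G\Phi<\ord_G\Psi$. This contradicts the definition of $\Psi$.
\end{proof}

\begin{lemma}\label{lem-lc}
Consider an ordinary $\QQ$-factorial polarized pair of dimension $n\in\{2,3\}$ and level $c>\ell_{n-1}$. Then $(Z,\Delta)$ is klt and $(Z,\Delta+S)$ is lc.
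\end{lemma}
\begin{proof}
The first claim is Proposition~\ref{prop-level}(ii). Suppose that the lc threshold $c'\ge c$ of $S$ is less than $1$. Since $c'>1/2$, no component of $\Delta+c'S$ has coefficient one. Extract a single lc place $G$ of $(Z,\Delta+c'S)$ \cite[Corollary 1.4.3]{BCHM}. The proper transform of $S$ is ample over $Z$. By adjunction, a general fibre of the normalization of $G$ over its centre is a polarized pair of level $c'$ and dimension less than $n$. This is impossible.
\end{proof}

\begin{definition}
A \emph{basic pair} is an ordinary polarized pair such that $Z$ is $\QQ$-factorial with $\rho(Z)=1$, $(Z,\Delta)$ is klt, $(Z,\Delta+S)$ is lc, and $S$ is a prime divisor. The group $\Cl(Z,\Delta)$ is then finitely generated of rank one. With $n=\dim Z$ we put
\[
q=|\Cl(Z,\Delta)/\ZZ S|,\qquad \sigma=S^n,\qquad d=q\sigma .
\]
The \emph{degree} of a divisor $A$ is defined by $A\equiv(\deg A)S$.
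\end{definition}

The degrees of $\Delta$-integral divisors lie in $\frac1q\ZZ$. In particular,
\begin{equation}\label{eq-q}
q\ge1/a .
\end{equation}

\begin{proposition}\label{prop-red}
Consider a polarized pair of dimension $n\in\{2,3\}$ and level $c>\ell_{n-1}$, with $2a<1-\ell_{n-1}$. If $n=3$, assume that $N$ is not big. Then there is an $n$-dimensional basic pair of defect at most $a$. If moreover $L\equiv\tau A$ for a $\QQ$-Cartier $\Delta$-integral divisor $A$, then this basic pair has $d\ge\tau L^n$.
\end{proposition}
\begin{proof}
The pair $(Z,\Delta)$ is klt. By Lemma~\ref{lem-member} we may assume that it is ordinary. Apply~\ref{oper}(ii) with a $(K_Z+\Delta)$-MMP. The base is a point because $c>\ell_{n-1}$. The volume of $S$ does not decrease, and the relation $S\equiv\tau A$ persists. Thus $|\Cl(Z,\Delta)/\ZZ S|\ge\tau$.

By Lemma~\ref{lem-lc}, $(Z,\Delta+S)$ is lc, so $S=\sum P/m_P$. Suppose that this sum has two or more terms. Moving a term of least degree into $\Delta$ gives a non-klt polarized pair of level at least $1-2a>\ell_{n-1}$, which is impossible. Hence $S=P/m$. Remove $P$ from $\Delta$ and replace $S$ by $P$. This divides $a$ by $m$, multiplies $S^n$ by $m^n$, and does not change $\Cl(Z,\Delta)/\ZZ S$.
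\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop-level}]
A polarized surface of level $c>41/42$ has defect less than $1/42$. Proposition~\ref{prop-red} then contradicts Theorem~\ref{th-Kollar}(i).
\end{proof}

\section{Slopes of the tangent sheaf}\label{sec-slopes}
\begin{definition}
A \emph{frame} is a triple $(Y,E,M)$, where $Y$ is smooth and projective, $E$ is a reduced simple normal crossing divisor, $M$ is admissible, and $K_Y+M$ is linearly equivalent to an effective divisor supported on $E$.
\end{definition}

A frame induces a frame on any higher log resolution, by adding the exceptional divisors to $E$. It also induces one on a general fibre of any contraction.

\begin{lemma}\label{lem-mmp}
Let $(F,E,M)$ be a frame with $E$ big. Let $Q$ be a nef $\QQ$-divisor and let $0<c<1$ be rational. Assume that $K_F+E+cM+Q$ is not pseudo-effective, and let $F\dashrightarrow F'\to T$ be a Mori fibre space obtained by its MMP. Then a general fibre of $F'\to T$, with $\Delta=E'$, $S=0$ and $N=M$, is a non-klt polarized pair of level $c$.
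\end{lemma}
\begin{proof}
Primes denote push-forwards. The divisor $K_F+E+M$ is linearly equivalent to an effective divisor with support $E$, so it is big. Hence $K_{F'}+E'+M'$ is ample over $T$, and $E'$ dominates $T$. On the other hand, $K_{F'}+E'+cM'$ is anti-ample over $T$. So $M'$ is ample over $T$ and $c<1-a<1$. The MMP preserves generalized lc singularities, and so does dropping $Q$.
\end{proof}

\begin{pusto}
Let $(Y,E,M)$ be a frame of dimension $t$, and let $\alpha$ be a movable curve class with $M\cdot\alpha=1$. Degrees are computed against $\alpha$. Let
\[
\gamma_1\ge\dots\ge\gamma_t
\]
be the Harder--Narasimhan slopes of $T_Y(-\log E)$, repeated according to rank. We call $j<t$ a \emph{break} if $\gamma_j>\gamma_{j+1}$, and denote by $\FFF_j$ the corresponding term of rank $j$. Reflexive tensor products of semistable sheaves are semistable \cite{GKP}.

If $\gamma_j>0$, then $\FFF_j$ is closed under brackets for reasons of slope. By \cite[Theorem 1.1]{CP} its leaves are algebraic. After blowing up $Y$ and pulling $\alpha$ back, we may assume that they are the general fibres $F$ of a contraction.

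We use the following positivity theorem (\cite[Theorem 3.4]{CP}, \cite[Proposition 4.1]{Dr}). Let $\FFF$ be the foliation given by a contraction, and let $(Y,\Gamma)$ be log smooth and lc. If $K_F+\Gamma|_F$ is pseudo-effective, then so is $K_{\FFF}+\Gamma^{\rm hor}$. In our situation $K_\FFF+E^{\rm hor}=-c_1(\FFF_j)$. Approximating a nef $\QQ$-divisor $Q$ by ample ones, we get
\begin{equation}\label{eq-psef}
K_F+(E+Q)|_F\ \text{pseudo-effective}\quad\Longrightarrow\quad \gamma_1+\dots+\gamma_j\le Q\cdot\alpha .
\end{equation}
\end{pusto}

\begin{proposition}\label{prop-slope}
Let $j$ be a break with $\gamma_j>0$, and assume that $E$ is big on a general leaf of $\FFF_j$. Then $\deg\FFF_j<1$. If $j\le3$, then $\deg\FFF_j\le1-1/u_{j+1}$.
\end{proposition}
\begin{proof}
The divisor $K_F+(E+cM)|_F$ is big for $c$ close to $1$. If $j\le3$, it is pseudo-effective for every $c>\ell_{j-1}$, by Lemma~\ref{lem-mmp} and Proposition~\ref{prop-level}(ii). Apply~\eqref{eq-psef}.
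\end{proof}

\subsection*{Jets}
The next lemma refines the jet estimates of \cite{LZ} and \cite{BY} by recording the order of vanishing along an invariant divisor.

Let $\FFF$ be either $T_Y(-\log E)$ or a term of its filtration. Let $j$ be its rank, and assume that $\gamma_j>0$. Near a very general point $y$, choose analytic coordinates $z_i$ such that $\FFF$ and each $\FFF_i\subset\FFF$ are spanned by the first coordinate vector fields. Order the exponents $v\in\ZZ_{\ge0}^j$ by increasing $|v|$, then by decreasing $\gamma\cdot v=\sum\gamma_iv_i$, then lexicographically. The \emph{leading exponent} of a function on the leaf through $y$ is the first exponent occurring in its Taylor series.

\begin{lemma}\label{lem-jets}
Let $G$ be a prime divisor to which $\FFF$ is tangent. Let $s_\nu\in H^0(Y,D-k_\nu G)$, $k_\nu\ge0$, be finitely many sections of a line bundle $\OOO(D)$ which are linearly independent on a general leaf. Let $U$ be the set of leading exponents of their nonzero linear combinations. Then $U$ is closed under decreasing a coordinate, and
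\[
\sum_{v\in U}\gamma\cdot v\le\sum_\nu(D-k_\nu G)\cdot\alpha .
\]
\end{lemma}
\begin{proof}
An exponent $v$ is not in $U$ exactly when the vector $(\partial^vs_\nu)_\nu$ is a meromorphic combination of the vectors for earlier exponents. Differentiating such a relation gives the first claim.

Put $\KKK_0=\bigoplus\OOO(k_\nu G)$. Let $\KKK_i\subset\KKK_0$ consist of the $(h_\nu)$ such that $\sum h_\nu\,\xi_1\cdots\xi_ls_\nu=0$ for all $l<i$ and all local sections $\xi_1,\dots,\xi_l$ of $\FFF$. These vector fields preserve the ideals $\OOO(-kG)$. So the same expression with $l=i$ defines an embedding
\[
\KKK_i/\KKK_{i+1}\hookrightarrow(\operatorname{Sym}^i\FFF)^\vee\otimes\OOO(D).
\]
At $y$, its image is the space of initial forms of degree $i$. The target is filtered by the weight $\gamma\cdot v$, with semistable quotients of slopes $D\cdot\alpha-\gamma\cdot v$. Hence
\[
\deg(\KKK_i/\KKK_{i+1})\le\sum_{v\in U,\ |v|=i}(D\cdot\alpha-\gamma\cdot v).
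\]
Since $\KKK_i=0$ for $i\gg0$, summation over $i$ proves the lemma.
\end{proof}

\begin{corollary}\label{cor-jets}
Let $\pi\colon Y\to X$ be a birational morphism onto a normal projective variety, such that $\alpha$ is orthogonal to the exceptional divisors. Let $L$ be a nef and big $\QQ$-divisor on $X$ of degree $1$. Assume that all $\gamma_i>0$.
\begin{enumerate}
\item $L^t\le(1+1/t)^t/(\gamma_1\cdots\gamma_t)$.
\item If $L$ is ample and $Z\subset\pi_*E$ is a $\QQ$-Cartier prime divisor numerically proportional to $L$, then $L^t\le1/(\gamma_1\cdots\gamma_t)$.
\item If $X$ is $\QQ$-factorial with $\rho(X)=1$, and $t-1$ is a break whose foliation is given by a rational pencil with general member $F$, then $L^{t-1}\cdot F\le1/(\gamma_1\cdots\gamma_{t-1})$.
\end{enumerate}
\end{corollary}
\begin{proof}
Among sets of exponents of a given size, the mean of $\gamma\cdot v$ is least on a simplex $\{\gamma\cdot v\le r\}$. Asymptotically, this simplex has $r^j/(j!\,\gamma_1\cdots\gamma_j)$ lattice points, and the mean on it is $jr/(j+1)$.

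For (i), apply the lemma to a basis of $H^0(kL)$, with all $k_\nu=0$.

For (ii), use a basis of $H^0(kZ)$ adapted to the order of the pole along $Z$. The mean pole order is asymptotically $tk/(t+1)$, which removes the factor $(1+1/t)^t$.

For (iii), restrict $H^0(kF)$, viewed as a space of functions, to another very general member of the pencil. These restrictions form an increasing sequence of spaces of dimensions asymptotic to $F^tk^{t-1}/(t-1)!$. Choose functions giving a basis adapted to this sequence. Their mean pole order along $F$ is asymptotically $(t-1)k/t$. Apply the lemma to $\FFF_{t-1}$, with $G$ the proper transform of $F$.
\end{proof}

\begin{corollary}\label{cor-degree}
Let $(Y,E,M)$ be a frame of dimension $t\in\{3,4\}$, and let $\pi\colon Y\to X$ be a birational morphism onto a normal projective variety. Assume that $E$ consists of the exceptional divisors and the proper transform of an ample $\QQ$-Cartier prime divisor $Z$. Assume that $L=\pi_*M$ is $\QQ$-Cartier, $L\equiv\tau Z$ with $\tau>0$, and $K_X+Z+L\equiv aL$ with $a<1/u_t$. Then the slopes with respect to $\alpha=\pi^*L^{t-1}/L^t$ are positive, $\deg\FFF_j\le1-1/u_{j+1}$ at every break, and
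\[
L^t\le\frac1{\gamma_1\cdots\gamma_t}\le\frac{u_t^2}{1-u_ta}.
\]
\end{corollary}
\begin{proof}
The divisor $E$ is big, so Proposition~\ref{prop-slope} applies. The positive slopes have sum at least $1-a>1-1/u_t$. Hence all the slopes are positive. Now use Corollary~\ref{cor-jets}(ii), and Lemma~\ref{lem-major} with $\beta_i=1/(u_i+1)$ for $i<t$ and $\beta_t=1/u_t-a$.
\end{proof}

\subsection*{The cone over a basic pair}
\begin{pusto}\label{cone}
Let $(Z,\Delta+S)$ be a basic pair of dimension $n$. Put
\[
R=\bigoplus_{A\in\Cl(Z,\Delta)}H^0(Z,\lfloor A\rfloor),\qquad C=\Spec R .
\]
This is the Cox ring of the orbifold $(Z,\Delta)$. It is obtained by taking the abelian cover defined by the torsion of $\Cl(Z,\Delta)$, and then the Seifert cone defined by a generator modulo torsion \cite{K04}. ``Homogeneous'' refers to the grading by $\Cl(Z,\Delta)$.

Each prime divisor $P\subset Z$ gives a homogeneous element $x_P$ of degree $\deg(P/m_P)$, whose divisor on $C$ is reduced. Every Weil divisor invariant under the grading group is a combination of these. So every graded reflexive $R$-module of rank one is free on a homogeneous generator. In particular, the canonical module is generated by a form $\omega$ of degree $1-a$. As a cone over a log Fano pair, $C$ is klt. Hence it is canonical.

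Let $\bar C=C\cup Z_\infty$ be the projective cone, let $f=x_S$, and let $L$ be the polar divisor of $f$ on $\bar C$. Counting functions of bounded degree gives $L^{n+1}=q\sigma=d$. We have
\[
\dv(\omega/f)=aL-Z_\infty-\{f=0\}.
\]
Near $Z_\infty$, the pair $(\bar C,Z_\infty+\{f=0\})$ is lc because $(Z,\Delta+S)$ is. So $\omega/f$ has no pole along any divisor over $\bar C$ centred in $Z_\infty$.

Take a log resolution $Y$ on which $f$ is a morphism to $\PP^1$, and let $M$ be its fibre over $\infty$. By the above, $\dv(\omega)+M$ is effective and is supported on $Z_\infty$ and the exceptional divisors. Thus Corollary~\ref{cor-degree} applies to $\bar C$:
\begin{equation}\label{eq-d}
d\le\frac{u_{n+1}^2}{1-u_{n+1}a}\qquad\text{if } n\in\{2,3\}\text{ and } a<1/u_{n+1}.
\end{equation}
\end{pusto}

\section{The surface case}\label{sec-surf}
In this section we show that Koll\'ar's bounds improve when the complement of the reduced boundary has a large abelian cover.

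\begin{lemma}\label{lem-restr}
Let $Z$ be a normal projective surface, $\Delta$ a standard boundary with $\lfloor\Delta\rfloor=0$, and $S\simeq\PP^1$ an ample curve. Assume that $(Z,\Delta+S)$ is plt along $S$ and that $\Delta_S$ has three points, of orders $m_1,m_2,m_3$. Then the torsion subgroup of $\Cl(Z,\Delta)/\ZZ S$ has order at most $m_1m_2m_3\,S^2$.
\end{lemma}
\begin{proof}
This number is the order of $\Cl(S,\Delta_S)/\ZZ S|_S$. So it is enough to show that a torsion class in $\Cl(Z,\Delta)$ with trivial restriction to $S$ is trivial. If the class has order $k$, then the preimage of $S$ in the associated cyclic cover has $k$ components. This preimage is connected because it is ample, and normal because the cover is plt along it. Hence $k=1$.
\end{proof}

\begin{proposition}\label{prop-basic2}
A basic pair of dimension two has $a\ge\theta(q)$.
\end{proposition}
\begin{proof}
We know that $a\ge1/42$, and we may assume that $a<1/6$. If $\sigma\ge1$, then $q\le36/(1-6a)$ by~\eqref{eq-d}, which says that $a\ge1/6-6/q$.

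If $\sigma<1$, then $\kappa=(K_Z+\Delta+S)\cdot S=a\sigma$ is less than $a$. Lemma~\ref{lem-curve} applies to the normalization of $S$, so the pair is plt along $S$. Lemma~\ref{lem-restr} gives $q<m_1m_2m_3$. Therefore $a>\kappa\ge\theta(q)$.
\end{proof}

\begin{proposition}\label{prop-affine}
Let $(Y,\Delta+\Theta)$ be a projective lc surface, with $\Delta$ standard, $\lfloor\Delta\rfloor=0$ and $\Theta$ reduced. Assume that
\begin{enumerate}
\item $K_Y+\Delta+\Theta$ is ample and $\QQ$-linearly equivalent to an effective divisor with support $\Theta$;
\item there are an integer $b\ge1$ and a rational function $\varphi$, which is not a $p$-th power for any prime $p\mid b$, such that $\frac1b\dv\varphi$ is $\Delta$-integral outside $\Theta$.
\end{enumerate}
Then $(K_Y+\Delta+\Theta)^2\ge\theta(b)^2$.
\end{proposition}
\begin{proof}
Let $H$ be the pull-back of $K_Y+\Delta+\Theta$ to a dlt modification, and let $\Theta_1$ be the proper transform of a component of $\Theta$. Put $\kappa=H\cdot\Theta_1>0$. Let $\delta$ be the largest number such that $H-\delta\Theta_1$ is pseudo-effective. As in \cite{K94}, $H^2\ge\delta\kappa$. We show that both factors are at least $\theta(b)$.

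Suppose that $\delta<\delta'<\theta(b)$, and run the $(H-\delta'\Theta_1)$-MMP. Since $H$ is big, $\Theta_1$ is horizontal on the resulting Mori fibre space. A general fibre, with $S=\Theta_1$, is an ordinary polarized pair of level $1-\delta'>5/6$ and defect $a<\delta'$. By Proposition~\ref{prop-level} and Lemma~\ref{lem-lc} it is a basic surface. In particular, all the other curves of coefficient one have been contracted. The complement of $S$ has no non-constant units, so $\frac1b\dv\varphi$ defines an element of order $b$ in its class group. Thus $q\ge b$, contradicting Proposition~\ref{prop-basic2}.

Now suppose that $\kappa<\theta(b)$. By Lemma~\ref{lem-curve}, the pair $(Y,\Delta+\Theta)$ is plt along the chosen component, which therefore meets no other component of $\Theta$. By (i), $\Theta$ is connected. So $\Theta$ is irreducible, $H\equiv\delta\Theta_1$, and $\Theta^2=\kappa/\delta<1$. Lemma~\ref{lem-restr} gives $b<m_1m_2m_3$. Then $\kappa\ge\theta(b)$ by Lemma~\ref{lem-curve}, a contradiction.
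\end{proof}

\section{The threefold case}\label{sec-three}
Throughout this section $(Z,\Delta+S)$ is a basic pair of dimension three with
\[
a<1/1806 .
\]

\begin{proposition}\label{prop-three}
We have $d\le459$ and $a>1/5000$.
\end{proposition}

By~\eqref{eq-d} we have $d<1806$. Hence $\sigma<1$ by~\eqref{eq-q}. For a prime divisor $P\ne S$ put $c_P=\deg(P/m_P)$.

\subsection*{There are no divisors of small degree}
\begin{lemma}\label{lem-lower}
For every prime divisor $P\ne S$,
\[
c_P>\tfrac17\qquad\text{and}\qquad\sqrt\sigma\,(a+c_P)\ge\tfrac16-42a .
\]
\end{lemma}
\begin{proof}
In this proof $S$ stands for its normalization, and $L$ for the restriction of the divisor $S$ to it. The pair $(S,\Delta_S)$ is lc, and $A:=K_S+\Delta_S\sim_\QQ aL$. Since $A^2=a^2\sigma<1/42^2$, Theorem~\ref{th-Kollar}(ii) shows that $\lfloor\Delta_S\rfloor=0$.

Let $\Lambda$ be the image of $\Cl(Z,\Delta)$ in $\Cl(S,\Delta_S)$. Among the nonzero effective divisors with class in $\Lambda$, choose $D\sim_\QQ cL$ with $c$ minimal. Then $c\le c_P$. Let $b$ be the order of $A$ in $\Lambda/\ZZ D$, and write
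\[
\dv\varphi=kD-bA .
\]
Here $k\ge1$, so $b\ge c/a$.

We claim that $\varphi$ is not a $p$-th power for any prime $p\mid b$. Otherwise $\frac kpD\sim\frac bpA$, and $p\nmid k$ by the choice of $b$. Then $\frac1pD$ is $\Delta_S$-integral with class in $\Lambda$, contrary to the choice of $D$.

Let $\tilde S\to S$ be a log resolution over a neighbourhood of $\Supp D$ which is an isomorphism outside $\Supp D$. Let $E$ be the reduced preimage of $\Supp D$, and let $\tilde\Delta$ be the proper transform of the rest of $\Delta_S$. Then $K_{\tilde S}+\tilde\Delta+E$ is the pull-back of $A\sim_\QQ\frac acD$ plus an effective divisor supported on $E$. So it is big, and the log canonical model of $(\tilde S,\tilde\Delta+E)$ satisfies the assumptions of Proposition~\ref{prop-affine}. The push-forward of $K_{\tilde S}+\tilde\Delta+E$ to $S$ is at most $A+D$. Comparing volumes, we get
\begin{equation}\label{eq-key}
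\sqrt\sigma\,(a+c)\ge\theta(b)\ge\max\Bigl(\frac1{42},\ \frac16-\frac{6a}c\Bigr).
\end{equation}

If $c\le1/43$, then $a+c<1/42$. If $1/43\le c\le1/7$, then
\[
a+c+\frac{6a}c<\frac1{1806}+c+\frac1{301c}\le\frac16,
\]
because the middle expression is convex in $c$ and equals $1/6$ at both ends. In either case \eqref{eq-key} gives $\sigma>1$, which is false. Hence $c>1/7$, and the lemma follows from~\eqref{eq-key}.
\end{proof}

\subsection*{Divisors obtained from slopes}
\begin{lemma}\label{lem-459}
$d\le459$.
\end{lemma}
\begin{proof}
Let $\gamma_1\ge\dots\ge\gamma_4=\gamma$ be the slopes of the cone in~\ref{cone}, and let $r$ be the number of slopes equal to $\gamma$. We use Corollary~\ref{cor-degree} and Lemma~\ref{lem-major}. If $r\ge3$, comparison with
$(\frac12,\frac16-\frac a3,\frac16-\frac a3,\frac16-\frac a3)$ gives $d<434$. If $\gamma>1/7$, comparison with $(\frac12,\frac3{14}-a,\frac17,\frac17)$ gives $d<459$.

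So assume that $r\le2$ and $\gamma\le1/7$. By Lemma~\ref{lem-lower}, $R$ has no nonzero element of degree in $(0,\gamma]$.

A nonzero homogeneous reflexive $k$-form of degree $e$ on $C$ generates a subsheaf of $\Omega^{[k]}_{\bar C}(\log Z_\infty)$ of degree $-e$. So $e$ is at least the sum of the $k$ smallest slopes. For $k=r$, the maximal destabilizing subsheaf has rank one and is invariant under the grading group. On $C$ it is therefore generated by a homogeneous $r$-form $\eta$ of degree $r\gamma$, whose kernel is $\FFF_{4-r}$. Every homogeneous $r$-form of this degree is a constant multiple of $\eta$.

The form $\mathrm d\eta$ vanishes, since its degree is too small for an $(r+1)$-form. Let $\xi$ be the Euler vector field, normalized by $\xi x=(\deg x)x$, and put $\vartheta=\iota_\xi\eta$. Then $\mathrm d\vartheta=r\gamma\eta$, so $\vartheta\neq0$. For $r=1$ the form $\vartheta$ would be a function of degree $\gamma$. Hence $r=2$.

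The kernel of the $1$-form $\vartheta$ is spanned by $\FFF_2$ and $\xi$. It has algebraic leaves and descends to a foliation of corank one on $Z$. As $Z$ is rationally connected, this foliation is given by a pencil $\varphi\colon Z\dashrightarrow\PP^1$ with irreducible general member.

Let $P$ be a component of a member of this pencil. The form $\vartheta\wedge\mathrm d\log x_P$ is regular of degree $2\gamma$. Contracting with $\xi$ shows that it equals $-(\deg x_P)\eta$. So for two such components $P\neq P'$, a rational function on $Z$ of the form $x_P^k/x_{P'}^{k'}$ is a function of $\varphi$. Consequently every member of the pencil has irreducible support, and is defined by a power $x_i^{n_i}$ of some $x_i=x_{P_i}$.

Write $\varphi=g_1/g_0$, where $g_0,g_1\in R$ define two members, of degree $e$. The form
\[
\vartheta_0=(g_0\,\mathrm dg_1-g_1\,\mathrm dg_0)\big/\textstyle\prod x_i^{n_i-1}
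\]
is regular and has no zeros in codimension one. So $\vartheta$ is a multiple of it, and $\deg\vartheta_0\le2\gamma$. On the other hand $\iota_\xi\mathrm d\vartheta_0=(\deg\vartheta_0)\vartheta_0\ne0$, so $\deg\vartheta_0\ge2\gamma$. Thus
\[
2\gamma=e\Bigl(2-\sum(1-1/n_i)\Bigr).
\]
If at most two of the $n_i$ exceed $1$, then $2\gamma=\deg x_1+\deg x_2$, which is impossible.

Therefore exactly three of them exceed $1$, and $\sum_{i=1}^31/n_i>1$. The three sections $x_i^{n_i}$ are linearly dependent, so $\Spec\CC[x_1,x_2,x_3]$ is a Du Val singularity $\mathbb A^2/\Gamma$. The degrees of the two coordinates of $\mathbb A^2$ are positive, with sum $\sum\deg x_i-e=2\gamma$. No divisor of $C$ is mapped to the singular point. So the normalization $C'$ of a dominant component of $C\times_{\mathbb A^2/\Gamma}\mathbb A^2$ is a cone which is \'etale over $C$ in codimension one. It has a function of degree in $(0,\gamma]$, so $C'\to C$ has degree at least $2$.

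The logarithmic tangent sheaf of the projective cone $\bar C'$ is the pull-back of that of $\bar C$ in codimension one, and it has the same slopes. Apply Corollary~\ref{cor-jets}(ii) to $\bar C'$, and compare with $(\frac12,\frac13,\frac1{12}-\frac a2,\frac1{12}-\frac a2)$. We get $2d\le864/(1-6a)^2<870$.
\end{proof}

\subsection*{Divisors obtained from the index one cover}
\begin{lemma}\label{lem-nonvan}
There is a prime divisor $P\ne S$ with $c_P\le a+4(a/\sigma)^{1/3}$.
\end{lemma}
\begin{proof}
Let $U\to Z$ be the index one cover of $K_Z+\Delta+(1-a)S\sim_\QQ0$. It is cyclic of degree at least $1/a$, and is ramified to order $m_P$ over each $P\ne S$. Let $H$ be the pull-back of $S$, so that $H^3\ge\sigma/a$. There is a $3$-form $\omega$ on $U$ with
\[
\dv\omega=aH-H_{\rm red}.
\]
Let $Y\to U$ be an equivariant resolution; we write $H$ also for its pull-backs. Since $(Z,\Delta+(1-a)S)$ is klt, $\omega$ is regular on $Y$. So $Y$ is not uniruled.

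Moreover $H^1(Y,\OOO_Y)=0$. Indeed, $(U,H_{\rm red})$ is lc and is klt outside $H$, so $U$ has rational singularities. The eigensheaves of $\OOO_U$ have the form $\OOO_Z(\lfloor-A\rfloor)$, where $A$ is $\Delta$-integral and either ample or numerically trivial. Their $H^1$ vanishes by Kawamata--Viehweg vanishing: in the first case via Serre duality, and in the second because $-(K_Z+\Delta)$ is ample.

Fix a rational $\beta>4(a/\sigma)^{1/3}$ and a large divisible $k$. For a very general $x\in Y$, the members of $|k\beta H|$ of multiplicity greater than $4k$ at $x$ form a non-empty linear system. Let $k\Gamma$ be a general one. Let $\Phi_x$ be the sum of the prime divisors through $x$ having coefficient at least $1$ in $\Gamma$. These are fixed components of the system.

\emph{Case $\Phi_x\ne0$.} For general $x$ the divisors $\Phi_x$ form an algebraic family, compatible with the Galois action. They are linearly equivalent, since $H^1(Y,\OOO_Y)=0$. So $|\Phi_x|$ is an invariant linear system of positive dimension. The Galois group is cyclic, hence fixes two distinct members. Their ratio is a non-constant eigenfunction. As $Z\setminus S$ has no non-constant units, one of the two members contains the reduced preimage of some $P\neq S$. Therefore $c_P\le\Phi_x\cdot H^2/H^3\le\beta$.

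\emph{Case $\Phi_x=0$.} Take a log resolution $\mu\colon Y'\to Y$ of all the data which dominates the blowup of $x$. Choose $\Xi\ge0$ on $Y'$ with general coefficients such that $H-\Xi$ is ample. For small $\varepsilon>0$ and $0\le s\le1$ put
\[
Q_s=(\beta+\varepsilon)H-\varepsilon\Xi-s\mu^*\Gamma,\qquad D_s=K_{Y'}+\lceil Q_s\rceil .
\]
Each $Q_s$ is ample, so $D_s$ has no higher cohomology and no higher direct images on $Y$. As $s$ grows, $D_s$ drops by one prime divisor $G$ at a time. At each step, from $D_s+G$ to $D_s$, the quotient of the direct images is $\mu_*\OOO_G(D_s+G)$.

Near $x$ the sheaves $\JJJ_s=\mu_*\OOO(D_s)$ are ideals, with $\JJJ_0=\OOO$ and $\JJJ_1\subset\mathfrak m_x^2$. If a step changes the stalk at $x$, then $\mu(G)$ is the point $x$ or a curve through it, because $\Phi_x=0$. At the first such step, $\OOO/\JJJ_s$ is a torsion-free $\mu_*\OOO_G$-module near $x$. It follows that $\JJJ_s$ is the ideal of $\mu(G)$ and that $\mu(G)$ is normal, hence smooth, at $x$. This ideal is not contained in $\mathfrak m_x^2$. So there is a second such step; let $s$ and $G$ now refer to it.

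We claim that $H^0(G,D_s+G)\ne0$. This is clear if $\mu(G)$ is a point. Otherwise the normalization of $\mu(G)$ has positive genus, because $Y$ is not uniruled. The direct image of $\OOO_G(D_s+G)$ on this curve is nonzero, and all its twists by line bundles of degree zero have $H^1=0$. If it had no sections, its Fourier--Mukai transform on the Jacobian would vanish, contradicting \cite{Mu}.

Lifting a section, we get a nonzero form $h\omega\in H^0(Y',D_s+G)$. It vanishes at $x$, because the stalk has already dropped once. So $h$ is not constant. On $U$ we have
\[
\dv h+(a+\beta+\varepsilon)H\ge\dv h+aH-H_{\rm red}+\lceil(\beta+\varepsilon)H\rceil\ge0 .
\]
Some eigencomponent of $h$ is non-constant and satisfies the same bound. Its zeros give $P\neq S$ with $c_P\le a+\beta+\varepsilon$.

The degrees $c_P$ form a discrete set, so we may pass to the limit in $\beta$ and $\varepsilon$.
\end{proof}

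\begin{proof}[Proof of Proposition~\ref{prop-three}]
The first claim is Lemma~\ref{lem-459}. Put $v=\sigma/a$. By~\eqref{eq-q}, $v\le d\le459$. Lemmas~\ref{lem-lower} and~\ref{lem-nonvan} give
\[
\tfrac16-42a\le\sqrt{av}\,\bigl(2a+4v^{-1/3}\bigr)=\sqrt a\,\bigl(2a\sqrt v+4v^{1/6}\bigr).
\]
For $a\le1/5000$ the left-hand side exceeds $0.158$, while the right-hand side is at most $11.12/\sqrt{5000}<0.158$.
\end{proof}

\section{Construction}
From now on $V$ is as in Theorem~\ref{th-gen}. Let $W\to V$ be a small $\QQ$-factorialization. It is of Fano type, so the MMP can be run on it for any divisor.

\begin{pusto}\label{model}
By a \emph{Mori model} we mean a birational contraction $W\dashrightarrow X$ onto a $\QQ$-factorial Mori fibre space $X\to T$. Let $r$ be the dimension of its general fibre. On a common log resolution $\pi\colon Y\to X$, let $E$ be the sum of the $\pi$-exceptional divisors. Then $(Y,E,M)$ is a frame, and $\pi_*M\sim-K_X$.

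Let $\alpha$ be the class of a general complete intersection curve in a general fibre, normalized by $-K_X\cdot\alpha=1$. This curve lies in a smooth open set common to $X$, $Y$ and $W$. So we can regard $\alpha$ as a movable class on each of them.
\end{pusto}

\begin{lemma}\label{lem-model}
The slopes $\gamma_1,\dots,\gamma_r$ are positive with sum $1$, and the others are zero. At each break $j<r$, the divisor $E$ is big on a general leaf of $\FFF_j$.
\end{lemma}
\begin{proof}
On our curve $T_X/T_{X/T}$ is trivial. So $T_{X/T}$ has degree $1$ and contains every $\FFF_j$ with $\gamma_j>0$.

Suppose that such an $\FFF_j$ has rank $j<r$. Let $h\colon Y\to B$ be the contraction of its leaves, and let $H$ be a general very ample divisor on $B$. The divisor $D=\pi_*h^*H$ dominates $T$, hence is ample over $T$. So $\pi^*D$ is big on a general leaf. It differs from $h^*H$ by an exceptional divisor, so $E$ is big on the leaf. By Proposition~\ref{prop-slope}, $\deg\FFF_j<1$.

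The positive slopes have sum at least $1$. Hence the positive part of the filtration has rank $r$ and equals $T_{X/T}$.
\end{proof}

\begin{corollary}\label{cor-model}
Let $r\le4$, and let $\GGG\subset T_W$ be a saturated subsheaf of rank $j$. Then $\deg\GGG\le1$. If $\GGG$ does not contain $T_{X/T}$ at the generic point, then
\[
\deg\GGG\le1-1/u_{\min(j+1,\,r)} .
\]
\end{corollary}
\begin{proof}
We have $\deg\GGG\le\deg(\GGG\cap T_{X/T})\le\gamma_1+\dots+\gamma_i$, where $i$ is the rank of the intersection. It suffices to show that this sum is at most $1-1/u_{i+1}$ for $i<r$. At breaks this is Proposition~\ref{prop-slope}. It extends to all $i<r$ because the sequence $1-1/u_1,\dots,1-1/u_r,1$ is concave.
\end{proof}

Choose a Mori model with $r$ as large as possible. We treat the cases $r\le4$ and $r=5$ separately.

\section{Case: $r\le4$}
\begin{proposition}\label{prop-fibre}
If $r\le4$, then $(-K_V)^5<4.3\cdot10^6$.
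\end{proposition}
\begin{proof}
Let $X_1\to T_1$ be the chosen model. Suppose that models $X_i\to T_i$ have been chosen for $i\le k$, and that the field $\bigcap\CC(T_i)\subset\CC(W)$ contains a non-constant function $\varphi$. Let $H$ be a general member of the pencil defined by $\varphi$. The $(-H)$-MMP gives a Mori model $X_{k+1}\to T_{k+1}$ on which $H$ is relatively ample. Hence $\varphi\notin\CC(T_{k+1})$.

All these fields are algebraically closed in $\CC(W)$, so the transcendence degree of their intersection drops at each step. After $m\le6-r$ steps in all, the intersection is $\CC$. Then no proper foliation with algebraic leaves contains all the $T_{X_i/T_i}$.

Let $\alpha_i$ be the classes from~\ref{model}. If $r=4$, put $\alpha=\frac23\alpha_1+\frac13\alpha_2$. If $r\le3$, put $\alpha=\frac1m\sum\alpha_i$. Consider the slopes of $T_W$ with respect to $\alpha$. At a break $j$ with $\gamma_j>0$, Corollary~\ref{cor-model} gives the following lower bounds for $1-\deg\FFF_j$.
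\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|cccc|c}
 & j=1&j=2&j=3&j=4&\beta\\ \hline
r=4&\frac13&\frac19&\frac1{63}&\frac1{126}&(\frac23,\frac29,\frac2{21},\frac1{126},\frac1{126})\\
r=3&\frac16&\frac1{18}&\frac1{18}&\frac1{18}&(\frac56,\frac19,\frac1{54},\frac1{54},\frac1{54})\\
r\le2&\frac18&\frac18&\frac18&\frac18&(\frac78,\frac1{32},\frac1{32},\frac1{32},\frac1{32})
\end{array}
\]
Since the slopes have sum $1$, they are all positive. Lemma~\ref{lem-major}, with $\beta$ as in the table, gives $1/\prod\gamma_i<1.71\cdot10^6$. By Corollary~\ref{cor-jets}(i), $(-K_V)^5<(6/5)^5\cdot1.71\cdot10^6<4.3\cdot10^6$.
\end{proof}

\section{Case: $r=5$}
Now $X$ is a $\QQ$-factorial Fano fivefold with $\rho(X)=1$. It need not be Gorenstein. Put $L=-K_X$, so that $(-K_V)^5\le L^5$. By Lemma~\ref{lem-model} and Proposition~\ref{prop-slope}, at the breaks $j=1,2,3$ we have $\deg\FFF_j\le\frac12,\frac56,\frac{41}{42}$ respectively.

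\subsection*{Subcase $\gamma_4=\gamma_5$}
Comparison with $(\frac12,\frac13,\frac17,\frac1{84},\frac1{84})$ and Corollary~\ref{cor-jets}(i) give $L^5<10^6$.

\medskip
In the remaining subcases $\FFF_4$ is defined. Since $X$ is rationally connected, it is given by a pencil $X\dashrightarrow\PP^1$. Let $F_X$ be a general member. As $T_X/\FFF_4$ embeds into $\OOO_X(2F_X)$, we have $\gamma_5\le2\deg F_X$. Together with Corollary~\ref{cor-jets}(iii) this yields
\begin{equation}\label{eq-pencil}
L^5=\frac{L^4\cdot F_X}{\deg F_X}\le\frac{2\,L^4\cdot F_X}{\gamma_5}\le\frac2{\gamma_1\cdots\gamma_5}.
\end{equation}

\subsection*{Subcase $\gamma_4>\gamma_5\ge1/1806$}
Lemma~\ref{lem-major} and \eqref{eq-pencil} give $L^5\le2\cdot1806^2$. In case of equality,
\begin{equation}\label{eq-extremal}
\gamma=\Bigl(\frac12,\frac13,\frac17,\frac1{43},\frac1{1806}\Bigr),\qquad L\equiv3612F_X,\qquad L^4\cdot F_X=1806 .
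\end{equation}

\subsection*{Subcase $\gamma_4>\gamma_5$ and $\gamma_5<1/1806$}
\begin{proposition}\label{prop-last}
In this subcase $L^5<5.2\cdot10^6$.
\end{proposition}
\begin{proof}
Let $F\subset Y$ be a general fibre of the resolved pencil. We write $E$, $M$, $L$ also for the restrictions of $E$, $M$, $\pi^*L$ to $F$. By the negativity lemma, $L-M$ is $\QQ$-linearly equivalent to an effective divisor.

We must bound the volume of $L$, but only $M$ is Cartier. So we run the MMP with a mixture of the two. Choose a rational $\delta$ with $\gamma_5<\delta<1/1806$. By~\eqref{eq-psef}, the divisor
\[
K_F+E+(1-\delta)\bigl(\tfrac{49}{50}M+\tfrac1{50}L\bigr)
\]
is not pseudo-effective. Apply Lemma~\ref{lem-mmp} with $c=\frac{49}{50}(1-\delta)>\frac{41}{42}$. By Proposition~\ref{prop-level}(ii), the resulting Mori fibre space is a fourfold $F'$ with $\rho(F')=1$. Write
\[
K_{F'}+E'+M'\equiv aM',\qquad L'\equiv\lambda M',\qquad\lambda\ge1 .
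\]
Since the divisor of our MMP is anti-ample on $F'$,
\[
(1-\delta)\Bigl(1+\frac{\lambda-1}{50}\Bigr)<1-a .
\]
Hence $a<\delta$ and $\lambda<1+50/1805$. It follows that
\begin{equation}\label{eq-LM}
L^4\cdot F_X\le L'^4<1.12\,M'^4 .
\end{equation}

Let $Z$ be a component of $E'$. Adjunction gives a polarized threefold of level $c$ and defect $a$, with polarization $L_Z=M'|_Z$ and admissible part $N$. It is klt by Proposition~\ref{prop-level}(ii). Since any two divisors on $F'$ meet, $E'=Z$. Write $M'\equiv\tau Z$, so that $M'^4=\tau L_Z^3$. By the definition of a frame, $K_{F'}+Z+M'\sim eZ$ for an integer $e\ge1$. Hence $\tau=e/a>1806$.

Corollary~\ref{cor-degree} applies to $(F',Z)$ and gives $M'^4<1806$. So $L_Z^3<1$. A nef and big Cartier divisor has volume at least $1$, and therefore $N$ is not big.

Now apply Proposition~\ref{prop-red} with $A=Z|_Z$. We get a basic threefold of defect at most $a$ with $d\ge\tau L_Z^3=M'^4$. By Proposition~\ref{prop-three}, $M'^4\le459$ and $\delta>1/5000$. Letting $\delta$ tend to $\gamma_5$, we get $\gamma_5\ge1/5000$. By \eqref{eq-pencil} and~\eqref{eq-LM},
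\[
L^5\le2\cdot1.12\cdot459\cdot5000=5140800 .\qedhere
\]
\end{proof}

This proves the inequality in Theorem~\ref{th-gen}.

\section{Case: $(-K_V)^5=2\cdot1806^2$}
By the previous two sections, $r=5$, $L^5=(-K_V)^5$, and \eqref{eq-extremal} holds. On $Y$, the difference between $\pi^*L$ and the pull-back of $-K_V$ is effective by the negativity lemma. It is zero by~\eqref{eq-drop}. So $X$ is the anti-canonical model of $V$, and it remains to identify $X$.

Put $w=(1806,1204,516,84)$, so that $w_i=3612\gamma_i$ and $\sum w_i=3610$. Let $F\subset Y$ be the member of the pencil through a very general point $y$. Let $z_1,\dots,z_4$ be the coordinates on $F$ at $y$ used in Lemma~\ref{lem-jets}, and give $z_i$ the weight $w_i$.

\begin{lemma}\label{lem-sep}
For every $m\ge0$, the sections of $mF_X$ realize all jets of weight at most $m$ on $F$ at $y$.
\end{lemma}
\begin{proof}
Let $U_k$ be the set of leading exponents of $H^0(X,kF_X)|_F$. Equality holds in Corollary~\ref{cor-jets}(iii). By its proof, $U_k$ differs from $\{v: w\cdot v\le k\}$ in $o(k^4)$ elements. Since $U_k$ is closed under decreasing a coordinate, it contains $\{v:w\cdot v\le(1-\varepsilon)k\}$ for any fixed rational $\varepsilon>0$ and large divisible $k$. The Taylor coefficients with exponents in $U_k$ can be prescribed arbitrarily. So there are four sections of $kF_X$ whose terms of lowest weight on $F$ are $z_i^{k_i}$, where $k_iw_i=(1-\varepsilon)k$.

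Let $\mathfrak b\subset\OOO_F$ be the ideal they generate. At $y$ it has the same integral closure as $(z_1^{k_1},\dots,z_4^{k_4})$. Hence $y$ is an isolated zero of $\mathfrak b$, and the multiplier ideal $\JJJ(\mathfrak b^{s/k})$ is spanned at $y$ by the monomials $z^v$ with
\[
w\cdot v+3610>(1-\varepsilon)s .
\]
Put $Q=\pi^*((m-1)F_X-K_X)\equiv(m+3611)\pi^*F_X$. Choose $s<m+3611$ and $\varepsilon$ such that $(1-\varepsilon)s>m+3610$. By Nadel vanishing, the sections of $K_F+\lceil Q\rceil|_F$ realize all jets of weight at most $m$ at $y$. They extend to sections of $K_Y+F+\lceil Q\rceil$ by Kawamata--Viehweg vanishing. The push-forward of this divisor to $X$ is linearly equivalent to $mF_X$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{th-gen}]
Let $s_0,s_1\in H^0(X,F_X)$ span the pencil. By Lemma~\ref{lem-sep} there are $x_i\in H^0(X,w_iF_X)$ whose terms of lowest weight on $F$ are the $z_i$. Their differentials along $F$ are independent at $y$. So $x_1,\dots,x_4,s_0,s_1$ generate a polynomial subring of $\bigoplus H^0(X,mF_X)$. The volume of this subring is
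\[
\frac1{w_1w_2w_3w_4}=\frac{2\cdot1806^2}{3612^5}=F_X^5 .
\]
If the six sections had a common zero, all elements of degree $m$ of the subring would vanish to order at least $\varepsilon m$ along a fixed divisor over $X$, for some $\varepsilon>0$. This contradicts~\eqref{eq-drop}. So they define a finite morphism $X\to\PP(1806,1204,516,84,1,1)$. It has degree one, by the equality of volumes, and the target is normal. Hence it is an isomorphism. This proves Theorems~\ref{th-gen} and~\ref{th-main}.
\end{proof}

\begin{thebibliography}{BCHM}
\bibitem[Amb]{Amb} F. Ambro, \emph{Ladders on Fano varieties}, J. Math. Sci. \textbf{94} (1999), 1126--1135.
\bibitem[BKN]{BKN} G. Balletti, A. Kasprzyk, B. Nill, \emph{On the maximum dual volume of a canonical Fano polytope}, arXiv:1611.02455.
\bibitem[BDY]{BDY} P. Bie, P. Du, Z. Yu, \emph{Sharp polynomial upper bounds for anticanonical volumes}, arXiv:2610.10537.
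\bibitem[BY]{BY} P. Bie, Z. Yu, \emph{Sharp anticanonical volume bounds for Gorenstein Fano fourfolds of Picard number one}, arXiv:2610.09419.
\bibitem[B1]{Bir} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021), 347--405.
\bibitem[B2]{Bir4} C. Birkar, \emph{Anticanonical volume of Fano 4-folds}, arXiv:2205.05288.
\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.
\bibitem[BZ]{BZ} C. Birkar, D.-Q. Zhang, \emph{Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs}, Publ. Math. IH\'ES \textbf{123} (2016), 283--331.
\bibitem[CP]{CP} F. Campana, M. P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES \textbf{129} (2019), 1--49.
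\bibitem[Dr]{Dr} S. Druel, \emph{On foliations with nef anti-canonical bundle}, Trans. Amer. Math. Soc. \textbf{369} (2017), 7765--7787.
\bibitem[FKL]{FKL} M. Fulger, J. Koll\'ar, B. Lehmann, \emph{Volume and Hilbert function of $\mathbb R$-divisors}, Michigan Math. J. \textbf{65} (2016), 371--387.
\bibitem[GKP]{GKP} D. Greb, S. Kebekus, T. Peternell, \emph{Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016), 536--570.
\bibitem[JLL]{JLL} C. Jiang, H. Liu, J. Liu, \emph{Optimal upper bound for degrees of canonical Fano threefolds of Picard number one}, arXiv:2501.16632.
\bibitem[JZZ]{JZZ} C. Jiang, T. Zhang, Y. Zou, \emph{A canonical Fano threefold has degree $\le72$}, arXiv:2510.06856.
\bibitem[Kaw]{Kaw} Y. Kawamata, \emph{On effective non-vanishing and base-point-freeness}, Asian J. Math. \textbf{4} (2000), 173--181.
\bibitem[K1]{K94} J. Koll\'ar, \emph{Log surfaces of general type; some conjectures}, Contemp. Math. \textbf{162} (1994), 261--275.
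\bibitem[K2]{K04} J. Koll\'ar, \emph{Seifert $\mathbb G_m$-bundles}, arXiv:math/0404386.
\bibitem[K3]{K13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.
\bibitem[Laz]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.
\bibitem[LZ]{LZ} K. Lyu, K. Zhang, \emph{Quantized volume comparison for Fano manifolds, II}, arXiv:2608.17397.
\bibitem[Mu]{Mu} S. Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. \textbf{81} (1981), 153--175.
\bibitem[Pr]{Pr} Yu. Prokhorov, \emph{On the degree of Fano threefolds with canonical Gorenstein singularities}, Sb. Math. \textbf{196} (2005), 77--114; corrected version arXiv:math/0405347.
\bibitem[Vie]{Vie} E. Viehweg, \emph{Quasi-projective moduli for polarized manifolds}, Springer, 1995.
\end{thebibliography}
\end{document}
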